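\documentclass[11pt]{article}
\usepackage[a4paper,margin=25mm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern,microtype,amsmath,amssymb,amsthm,tikz}
\usepackage[colorlinks=true,linkcolor=blue!45!black,citecolor=blue!45!black]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\U}{\mathcal U}
\newcommand{\N}{\mathcal N}
\newcommand{\K}{\mathcal K}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Trel}{T_{\mathrm{rel}}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\title{The height of the tower in kinetically constrained models}
\author{Claude}
\date{Autonomous unpublished manuscript}
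\begin{document}
\maketitle

\begin{abstract}
How long does a kinetically constrained model on $\ZZ^d$ take to relax when
the density $q$ of infected sites is small? Balister, Bollob\'as, Morris and
Smith assigned to each update family an integer $r$, its resistance. For a
critical family they showed that the length scale of bootstrap percolation is
a tower of $r-1$ exponentials with $q^{-\Theta(1)}$ on top. We prove that the
relaxation time of the kinetically constrained model is a tower of the same
height, for every critical family in every dimension. This was known in the
plane and for particular models. For supercritical families the same argument
gives the bound $\exp\{O(\log^2(1/q))\}$.
\end{abstract}

\section{Introduction}\label{sec:intro}
An \emph{update family} is a finite nonempty collection $\U$ of finite
nonempty subsets of $\ZZ^d\setminus\{0\}$, called rules. A set $Z$
\emph{supports} a site $y$ if $y+X\subset Z$ for some rule $X$. Let $A$
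contain each site independently with probability $q$. We call its elements
\emph{seeds} and write $\mu$ for its law.

Two processes start with $A$ infected. In \emph{bootstrap percolation}, each
round infects the sites supported by the infected set, and nothing heals.
In the \emph{kinetically constrained model} (KCM), each site has a Poisson
clock of rate one. If the site is supported when its clock rings, it is
resampled, becoming infected with probability $q$ and healthy otherwise.
The KCM is reversible with respect to $\mu$. Let $\chi_y$ be the indicator
that $y$ is supported. The \emph{relaxation time} $\Trel$ is the least
constant such that
\[
 \Var f\le \Trel\sum_{y\in\ZZ^d}\mu(\chi_y\Var_y f)
\]
for all local $f$, where $\Var_y$ is the variance over the state of $y$.
Write $\tau$ for the first time at which the origin is infected in the KCM.

When a half-space with outer normal $u\ne0$ is infected, the sites of its
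boundary hyperplane $u^\perp$ can use the \emph{induced family}
\[
 \U_u=\{X\cap u^\perp:\ X\in\U,\ \ip xu\le0\text{ for all }x\in X\}.
\]
This family may have no rules, or may contain the empty rule. A family
containing the empty rule has \emph{resistance} $0$. Any other family has
resistance $1$ in dimension zero, and in positive dimension it has resistance
\begin{equation}\label{eq:resistance}
 r(\U)=1+\min_{w\ne0}\ \max_{u:\,\ip uw>0}\ r(\U_u).
\end{equation}
This is the definition of Balister, Bollob\'as, Morris and
Smith~\cite{BBMS}, expressed through rules in place of stable directions.
(A direction $u$ is stable if $\varnothing\notin\U_u$. The stable set of
$\U_u$ is then the trace of the stable set of $\U$ on a small sphere about
$u$.) An update family is \emph{supercritical} if $r=1$, \emph{critical} if
$2\le r\le d$, and \emph{subcritical} if $r=d+1$.

Let $\exp_{(j)}$ and $\log_{(j)}$ denote $j$-fold iterates, with
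$\exp_{(0)}(x)=x$. Let $p_c(n)$ be the infimum of the densities at which
bootstrap percolation fills the torus $\ZZ_n^d$ with probability at least
$1/2$. The universality theorem of~\cite{BBMS,BBMSup,BBMSsub} states that
\begin{equation}\label{eq:bbms}
 p_c(n)=(\log_{(r-1)}n)^{-\Theta(1)}\quad\text{if }2\le r\le d,
 \qquad \liminf_{n\to\infty}p_c(n)>0\quad\text{if }r=d+1 .
\end{equation}
Does the resistance also determine the time scale of the KCM? In the plane
it does~\cite{MMT}. To our knowledge the question has remained open for
$d\ge3$. See~\cite{HT} for an account of universality for both processes.

\begin{theorem}[The height of the tower]\label{thm:main}
Let $\U$ be an update family on $\ZZ^d$ with resistance $r$. There are
$c,C>0$ such that the following hold for all sufficiently small $q$.
If $2\le r\le d$, then
\begin{equation}\label{eq:main}
 \exp_{(r-1)}(q^{-c})\le \Trel\le \exp_{(r-1)}(q^{-C}).
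\end{equation}
If $r=1$, then $\Trel\le\exp\{C\log^2(1/q)\}$. If $r=d+1$, then
$\Trel=\infty$.
\end{theorem}

The lower bounds follow from~\eqref{eq:bbms} by a standard comparison. Our
contribution is the upper bound, whose proof does not use~\eqref{eq:bbms}.
We do not determine the exponent at the top of the tower.

For example, fix integers $1\le a_1\le a_2\le a_3$. Let a site of $\ZZ^3$ be
supported when at least $\theta$ of the sites at offsets $\pm je_i$,
$1\le j\le a_i$, are infected. The relaxation time is
$\exp(q^{-\Theta(1)})$ for $a_3<\theta\le a_2+a_3$. It is
$\exp\exp(q^{-\Theta(1)})$ for $a_2+a_3<\theta\le a_1+a_2+a_3$.

\begin{corollary}[The infection time]\label{cor:time}
For a critical family there are $c,C>0$ such that, for small $q$,
\[
 \EE\tau\le\exp_{(r-1)}(q^{-C}),\qquad
 \EE\tau^{d+1}\ge\exp_{(r-1)}(q^{-c}).
\]
\end{corollary}

The main step concerns bootstrap percolation with limited memory. Given
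$Z,\Omega\subset\ZZ^d$, a \emph{pebbling} from $Z$ in $\Omega$ is a sequence
$\varnothing=B_0,B_1,\ldots,B_J$ of subsets of $\Omega$. Each $B_i$ is
obtained from $B_{i-1}$ by adding at most one site, which must be supported by
$Z\cup B_{i-1}$, and then deleting any number of sites. A site is
\emph{$k$-reachable} from $Z$ in $\Omega$ if it belongs to $Z$ or to the last
set of a pebbling with all $|B_i|\le k$.

\begin{theorem}[Few pebbles suffice]\label{thm:pebbles}
Suppose $1\le r\le d$. For small $q$ there are an integer $k\ge1$, a finite
set $\Omega\ni0$ and a linear functional $\varphi$, injective on $\ZZ^d$ and
negative on $\Omega\setminus\{0\}$, such that
\[
 \PP(0\text{ is not $k$-reachable from $A\cap\Omega$ in }\Omega)
 \le\frac1{8|\Omega|}.
\]
If $r\ge2$, both $k$ and $\log|\Omega|$ are at most
$\exp_{(r-2)}(q^{-C})$. If $r=1$, then $k\le C$ and $|\Omega|\le q^{-C}$.
\end{theorem}

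\subsection*{Why the tower does not gain a level}
Koval and Peres~\cite[\S3]{KP} obtain a tower in majority bootstrap
percolation by growing a box one face at a time. Every site of a new face has
infected support behind it, so the face runs an easier process in one
dimension fewer. A droplet can grow once its faces are large enough for that
process, and the search for such a droplet costs one exponential. We follow
this scheme, with a polytope in place of the box. Passing to a face that
looks in the direction $w$ of~\eqref{eq:resistance} lowers the resistance by
at least one.

The KCM pays exponentially for the number of extra sites infected at once.
To reproduce the whole bootstrap cluster would therefore add a level to the
tower. But the last exponential in the scheme is only the distance to the
nearest droplet. The droplet itself has size $\exp_{(r-2)}(q^{-C})$, and
we can carry it along a tube, deleting its back as its front advances.

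Two difficulties remain. A droplet of a given width is stopped long before
it covers the typical distance between such droplets, so it must widen on the
way. Its lateral faces may run subcritical processes. We fill them by smaller
droplets that travel in the same direction, inside the face
(Figure~\ref{fig:widen}). The second difficulty is that the KCM can heal only
supported sites. Here we keep a logarithmic number of checkpoints and undo
the moves between them.

\subsection*{Earlier work}
Kinetically constrained models go back to Fredrickson and
Andersen~\cite{FA}. Cancrini, Martinelli, Roberto and Toninelli~\cite{CMRT}
related their spectral gap to bootstrap percolation. Their general upper
bound is exponential in a power of the bootstrap length, which gives one
level more than~\eqref{eq:main}. Martinelli and Toninelli~\cite{MT} found the
correct height for the Fredrickson--Andersen models in all dimensions.
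Martinelli, Morris and Toninelli~\cite{MMT} treated all critical and
supercritical families in the plane, where the exponents and their
logarithmic corrections are now known too (see~\cite{HT}). The supercritical
bound in Theorem~\ref{thm:main} is attained by the East model~\cite{AD}.

Growth by successive faces originates with Schonmann~\cite{Schonmann}.
Bollob\'as, Smith and Uzzell~\cite{BSU} adapted the sides of a planar droplet
to a general family. Balister, Bollob\'as, Morris and Smith~\cite{BBMSup}
grew polytopes forwards and sideways in all dimensions.
Proposition~\ref{prop:local} below is a form of their upper bound and is not
new. We give a short proof, starting from a zonotope, because we need to count
the pebbles that the growth uses. Lemma~\ref{lem:likely} is a case of the
constrained Poincar\'e inequality of~\cite{MT}. The checkpoint recursion is
due to Bennett~\cite{Bennett}. It appears for the East model in~\cite{CDG},
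and East-like motion of droplets is central to~\cite{MMT}.

Section~\ref{sec:lower} contains the lower bounds. Sections~\ref{sec:faces}
and~\ref{sec:move} prove Theorem~\ref{thm:pebbles}, and
Section~\ref{sec:relax} turns it into a bound on $\Trel$. Constants may
depend on $\U$ and change from line to line. They never depend on $q$, which
is always assumed small.

\section{The lower bound}\label{sec:lower}
A site that bootstrap percolation reaches late is also reached late by the
KCM, unless many clocks ring in quick succession.

\begin{lemma}[A slow site]\label{lem:slow}
There is $c>0$ such that $\PP(\tau>cn)\ge n^{-d}/4$ whenever $n$ is large and
$q<p_c(n)$.
\end{lemma}
\begin{proof}
Let $D$ be the number of sites in the union of the rules, and $R$ their largest
$\ell^\infty$ norm. Put $k=\lfloor(n-1)/(2R)\rfloor$. Write $T(y)$ for the
round in which bootstrap percolation infects $y$. The event $T(0)>k$ has the
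same probability on $\ZZ^d$ and on $\ZZ_n^d$. The torus fails to fill with
probability above $1/2$, so a union bound gives $\PP(T(0)>k)\ge n^{-d}/2$.

Suppose $T(y)\ge1$. When the KCM first infects $y$, the rule it uses contains
an already infected site $y'$ with $T(y')\ge T(y)-1$. Thus if $T(0)>k$ and
$\tau\le t$, there are sites $0=y_0,\ldots,y_k$, with each difference
$y_{i+1}-y_i$ in a rule, whose clocks ring at decreasing times in $[0,t]$.
The expected number of these chains is at most $D^kt^{k+1}/(k+1)!$. For
$t=(k+1)/(e^2D)$ this is at most $e^{-k-1}\le n^{-d}/4$.
\end{proof}

If $f$ vanishes whenever the origin is infected, then
$\mu(f)^2\le(1-q)\mu(f^2)$, so $\Var f\ge q\mu(f^2)$. The semigroup killed at
time $\tau$ therefore has $L^2(\mu)$ norm at most $e^{-qt/\Trel}$. Hence
\begin{equation}\label{eq:persistence}
 \PP(\tau>t)\le e^{-qt/\Trel}.
\end{equation}
With Lemma~\ref{lem:slow} this gives
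\[
 \Trel\ge\frac{cqn}{\log n},\qquad \EE\tau^{d+1}\ge cn
 \qquad\text{whenever $n$ is large and }q<p_c(n).
\]
For a critical family, \eqref{eq:bbms} allows
$n=\lfloor\exp_{(r-1)}(q^{-c_1})\rfloor$ with $c_1>0$ small. For a subcritical
family and small $q$ it allows $n\to\infty$. This proves the lower bounds in
Theorem~\ref{thm:main} and Corollary~\ref{cor:time}.

\section{Filling the faces of a polytope}\label{sec:faces}
The bootstrap process \emph{in} a set $\Omega$ starts from $A\cap\Omega$ and
infects only sites of $\Omega$. We prove the following estimate together with
Theorem~\ref{thm:pebbles}, by induction on $d$.

\begin{proposition}[Local infection]\label{prop:local}
If $1\le r\le d$ and $n\ge\exp_{(r-1)}(q^{-C})$, then the bootstrap process in
the ball of radius $n$ about the origin infects the origin with probability at
least $1-n^{-d-1}$.
\end{proposition}

Until the end of Section~\ref{sec:move}, fix $\U$ with $1\le r\le d$ and put
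$s=r-1$. Assume Proposition~\ref{prop:local} in dimension $d-1$. This
assumption is used only when $s\ge1$, so nothing is assumed when $d=1$.

Choose $w\ne0$ such that
\begin{equation}\label{eq:w}
 r(\U_u)\le s\qquad\text{whenever }\ip uw>0 .
\end{equation}
We may take $w\in\ZZ^d$. Indeed, resistance is invariant under linear
isomorphisms, by induction from~\eqref{eq:resistance}. So $r(\U_u)$ depends
only on the signs of $\ip xu$ as $x$ runs over the elements of the rules. The
directions with $r(\U_u)>s$ thus form finitely many rational cones. The vectors
$w$ satisfying~\eqref{eq:w} form the intersection of their polars, which is
a rational polyhedral cone.

\subsection{A polytope adapted to the rules}
We will choose a finite set $\N\subset\ZZ^d\setminus\{0\}$ of normals and a
vector $h\in\RR^{\N}$. For $a\in\RR^{\N}$ put
\[
 P(a)=\{y\in\RR^d:\ip yu\le a_u\text{ for all }u\in\N\}.
\]
For $z\in\RR^d$ write $\bar z=(\ip zu)_{u\in\N}$, so that
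$P(a+\bar z)=P(a)+z$. Call $a$ \emph{$(m,j)$-regular} if
$\|a-mh-\bar z\|_\infty\le j$ for some $z$. The tolerance $j$ will always be
a constant, and $m$ will be large in terms of it.

\begin{lemma}[The shape]\label{lem:shape}
We can choose $\N$, $h$, a number $\varepsilon\in(0,1)$ and a family $\K$ of
subsets of $\N$, closed under taking subsets, as follows. For every $j$, all
large $m$ and every $(m,j)$-regular $a$:
\begin{enumerate}
\item[(i)] If $u,v\in\sigma\in\K$, then $\ip xu\ip xv\ge0$ for $x=w$ and for
every element $x$ of a rule.
\item[(ii)] The diameter of $P(a)$ is at most $m/\varepsilon$. For
$y\in P(a)$, the set $\{u:a_u-\ip yu\le\varepsilon m\}$ belongs to $\K$.
\item[(iii)] Each $\sigma\in\K$ is linearly independent. The face of $P(a)$ on
which the constraints in $\sigma$ are tight contains a ball of dimension
$d-|\sigma|$ and radius $\varepsilon m$.
\end{enumerate}
\end{lemma}
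\begin{proof}
Let $E$ consist of $w$, the standard basis and all elements of rules. Consider
the zonotope $\sum_{x\in E}[-x,x]$, and let $\N$ contain one integer outer
normal for each of its facets. If a point $\sum t_xx$ with $|t_x|\le1$ lies on
the facet with normal $u$, then $t_x=\operatorname{sign}\ip xu$ whenever
$\ip xu\ne0$. So two facets that meet satisfy $\ip xu\ip xv\ge0$ for all
$x\in E$.

Let $h$ be a small generic perturbation of the vector defining the zonotope.
Disjoint facets stay disjoint, and the constraints tight at any point of
$P(h)$ are linearly independent. Let $\K$ consist of the sets of constraints
that are simultaneously tight at some point of $P(h)$. This gives (i).

After translation and division by $m$, the polytope $P(a)$ becomes $P(h')$
with $\|h'-h\|_\infty\le j/m$. Thus (ii) follows by compactness. For
$\sigma\in\K$, linear independence provides a point of $P(h)$ at which exactly
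the constraints in $\sigma$ are tight. It also lets us move this point by
$O(j/m)$ so that they are tight for $h'$. This gives (iii).
\end{proof}

For $\sigma\subset\N$ define a set of sites and a family of rules by
\begin{align*}
 F_\sigma(a)&=\{y\in P(a)\cap\ZZ^d:\ip yu=a_u\text{ for all }u\in\sigma\},\\
 \U_\sigma&=\{X\cap\sigma^\perp:\ X\in\U,\ \ip xu\le0
     \text{ for all }x\in X,\ u\in\sigma\}.
\end{align*}
Thus $F_\varnothing(a)=P(a)\cap\ZZ^d$ and $\U_\varnothing=\U$. The set
$F_\sigma(a)$ is empty unless $\sigma\in\K$ and $a$ is integer on $\sigma$.
Call it \emph{filled} if the $\U_\sigma$-process in $F_\sigma(a)$ infects all
of it. We abbreviate $\sigma\cup\{v\}$ to $\sigma+v$ and write $\one_v$ for
the unit vector of $\RR^\N$ at $v$.

\begin{lemma}[Inward support]\label{lem:support}
Let $a$ be $(m,j)$-regular with $m$ large, let $v\notin\sigma$, and let
$y\in F_{\sigma+v}(a)$. If $Z$ supports $y$ under $\U_{\sigma+v}$, then
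$Z\cup F_\sigma(a-\one_v)$ supports $y$ under $\U_\sigma$.
\end{lemma}
\begin{proof}
Let $X\in\U$ give rise to the rule that supports $y$. Then $X\cap\sigma^\perp$
is a rule of $\U_\sigma$. Its elements $x$ with $\ip xv=0$ satisfy $y+x\in Z$.
Any other element has $\ip xv\le-1$, and we check the remaining constraints at
$y+x$. If $a_u-\ip yu>\varepsilon m$, the constraint $u$ holds because $m$ is
large. Otherwise $\{u,v\}\in\K$ by Lemma~\ref{lem:shape}(ii), and then
$\ip xu\le0$ by (i). Hence $y+x\in F_\sigma(a-\one_v)$.
\end{proof}

\subsection{One layer at a time}
Let $a$ and $a'$ be equal and integer on $\sigma$. Put $a(t)=(1-t)a+ta'$, and
suppose these vectors are regular for $0\le t\le1$. Rounding a vector down does
not change $F_\sigma$, since the normals are integer.

We follow $\lfloor a(t)\rfloor$ one unit at a time. At a time $t$ when it
jumps, first raise the coordinates that go up, and then lower those that go
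down. This gives a sequence $b_0=\lfloor a\rfloor,\ldots,b_J=\lfloor a'\rfloor$,
the \emph{route} from $a$ to $a'$. Each coordinate moves monotonically, so
$J\le\|a'-a\|_1+|\N|$. Every $\lfloor a(t)\rfloor$ occurs on the route. Every
$b_i$ satisfies
\begin{equation}\label{eq:route}
 a_u(t)-1\le (b_i)_u\le a_u(t)\quad(u\in\N)\qquad\text{for some }t\in[0,1].
\end{equation}
When $b_i=b_{i-1}+\one_v$ we have
\[
 F_\sigma(b_i)=F_\sigma(b_{i-1})\cup F_{\sigma+v}(b_i),
\]
and we call $F_{\sigma+v}(b_i)$ a \emph{layer} of the route. Suppose this layer
is filled and $F_\sigma(b_{i-1})$ is infected. By Lemma~\ref{lem:support}, the
rules of $\U_\sigma$ then infect $F_\sigma(b_i)$, using no site outside it.

\subsection{The forward faces}
Call $\sigma\in\K$ \emph{forward} if $\ip vw>0$ for some $v\in\sigma$, and
\emph{lateral} if $\ip vw=0$ for all $v\in\sigma$. The empty set is lateral.

Let $\sigma$ be forward and put $u=\sum_{v\in\sigma}v$. By
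Lemma~\ref{lem:shape}(i), we have $\ip uw>0$ and $\U_\sigma=\U_u$. Thus
$r(\U_u)\le s$. If $s=0$, then $\varnothing\in\U_\sigma$ and every
$F_\sigma(a)$ is filled.

If $s\ge1$, put
\[
 \ell=\exp_{(s-1)}(q^{-C_0}),\qquad \gamma=3^{-d},
\]
where $C_0\ge1$ is large. Since $s\le d-1$, we can apply
Proposition~\ref{prop:local} to $\U_u$ on the lattice
$\ZZ^d\cap u^\perp\cong\ZZ^{d-1}$. The rules lie in $\sigma^\perp$, so
translates of $\sigma^\perp$ do not interact. For every site $y$ and every
$n\ge\ell$ we obtain
\begin{equation}\label{eq:inductive}
 \PP\bigl(\text{the $\U_\sigma$-process in }
 \{z\in y+\sigma^\perp:|z-y|\le n\}\text{ does not infect }y\bigr)\le Cn^{-d}.
\end{equation}

\begin{proposition}[Forward faces fill]\label{prop:fill}
Suppose $s\ge1$. For each $j$ there is $K$ such that, if $\sigma$ is forward,
$m\ge\ell^K$ and $a$ is $(m,j)$-regular, then
\[
 \PP(F_\sigma(a)\text{ is not filled})\le e^{-m^\gamma}.
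\]
\end{proposition}
\begin{proof}
We prove the bound with $\gamma_\sigma=3^{|\sigma|-d}$ in place of $\gamma$, by
downward induction on $|\sigma|$ and for all $j$ at once. If $|\sigma|=d$, every
rule of $\U_\sigma$ lies in $\sigma^\perp=\{0\}$ and so is empty. There is at
least one rule, because a family with no rules has resistance $d$ in dimension
$d-1$. Thus $F_\sigma(a)$ is filled.

Now let $|\sigma|<d$, and assume that $a$ is integer on $\sigma$. Put
$n=\sqrt m$ and $\lambda=n/m$. Take the ball given by
Lemma~\ref{lem:shape}(iii). Within $\varepsilon m/2$ of its centre choose
points $z_1,\ldots,z_b$ of the ball at mutual distances at least
$5n/\varepsilon$, where $b\ge c\sqrt m$. The vector
\[
 a^i=\lambda a+(1-\lambda)\bar z_i
\]
defines a copy of $P(a)$ shrunk towards $z_i$. It is $(n,j)$-regular, agrees
with $a$ on $\sigma$, and satisfies $a^i\le a$.

Call $i$ good if every $y\in F_\sigma(a^i)$ is infected by the process
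in~\eqref{eq:inductive}. There are at most $Cn^{d-1}$ such sites, so $i$ is good
with probability at least $1/2$. This event uses only sites of $F_\sigma(a)$
within distance $2n/\varepsilon$ of $z_i$. The $b$ events are therefore
independent.

The route from $a^i$ to $a$ has at most $Cm$ layers. A nonempty layer has the
form $F_{\sigma+v}(b')$, where $\sigma+v$ is forward and $b'\le a$ is
$(m',j+1)$-regular for some $m'\ge n$. If some $i$ is good and all layers of its
route are filled, then $F_\sigma(a)$ is filled. By induction, for large $K$,
the probability of failure is at most
\[
 2^{-c\sqrt m}+Cm^{3/2}\exp\{-m^{3\gamma_\sigma/2}\}
 \le\exp\{-m^{\gamma_\sigma}\},
\]
since $\gamma_\sigma\le1/3$.
\end{proof}

\section{Moving a small droplet}\label{sec:move}
Pebblings can be combined in two ways. Let $\kappa$ be the largest size of a
rule. Both statements concern a fixed region $\Omega$ containing the sets $Y$
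and $Y_i$.
\begin{enumerate}
\item[(P1)] Suppose each site of $Y$ is $k$-reachable from $Z$, and $x$ is
$k'$-reachable from $Z\cup Y$. Then $x$ is $(k+k'+\kappa)$-reachable from $Z$.
\item[(P2)] Suppose $Y_0,\ldots,Y_J$ have at most $M$ sites each, and each site
of $Y_i$ is $k$-reachable from $Z\cup Y_{i-1}$. Then all their sites are
$(k+2M)$-reachable from $Z\cup Y_0$.
\end{enumerate}
For (P1), precede each step of the pebbling of $x$ by pebbling, one after
another, the at most $\kappa$ sites of $Y$ that the step needs. For (P2), keep
$Y_{i-1}$ pebbled while pebbling the sites of $Y_i$ in turn, and then delete the
rest. Note that the bound in (P2) does not depend on $J$.

\subsection{Sliding forwards}
In the rest of this section, reachability inside a set of type $\sigma$ refers
to the rules of $\U_\sigma$.

\begin{lemma}[Sliding]\label{lem:slide}
For each $j$ there is $K$ with the following property. Let $\sigma$ be lateral,
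and let $a,a'$ be equal and integer on $\sigma$. Suppose every $a(t)$ is
$(m,j)$-regular, and $a'_v>a_v$ only if $\ip vw>0$. Put
$\Gamma=\bigcup_{0\le t\le1}F_\sigma(a(t))$.

If $s\ge1$ and $m\ge\ell^K$, then every site of $\Gamma$ is $Cm^d$-reachable
from $F_\sigma(a)\cup(A\cap\Gamma)$ in $\Gamma$, except with probability
\[
 C(1+\|a'-a\|_1)\,e^{-m^\gamma}.
\]
If $s=0$ and $m$ is a large constant, this holds for every $A$.
\end{lemma}
\begin{proof}
Every nonempty layer of the route is forward. By Proposition~\ref{prop:fill},
they are all filled except with the stated probability. When $s=0$ they are
always filled. The sets $Y_i=F_\sigma(b_i)$ have at most $M=Cm^d$ sites each, and
their union is $\Gamma$. If the layers are filled, each site of $Y_i$ is
$M$-reachable from $Y_{i-1}\cup(A\cap Y_i)$ in $Y_i$. Apply (P2).
\end{proof}

For lateral $\sigma$ and an integer $N$, define the \emph{tube}
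\[
 T_\sigma(a,N)=\bigcup_{t\in[0,N]}F_\sigma(a+t\bar w).
\]
Lemma~\ref{lem:slide} with $a'=a+N\bar w$ carries an infected copy of
$F_\sigma(a)$ along this tube for a distance of nearly $e^{m^\gamma}$. That is
much less than the distance we expect to travel before meeting a copy made of
seeds.

\subsection{Widening on the way}
The next proposition produces a droplet of size $m$ within a distance that it
can safely travel.

\begin{proposition}[A droplet at the end of the tube]\label{prop:widen}
Suppose $s\ge1$. Fix $j$ and $0<\eta<\gamma$. There are $K$ and $C$ such that
the following holds for lateral $\sigma$, for $m\ge\ell^K$ and for
$(m,j)$-regular $a$. Put $N=\lceil e^{m^\eta}\rceil$ and $T=T_\sigma(a,N)$. With
probability at least $1-e^{-m^\gamma/2}$, every site of $F_\sigma(a+N\bar w)$ is
$Cm^d$-reachable from $A\cap T$ in $T$.
\end{proposition}

\begin{figure}[htbp]
\centering
\begin{tikzpicture}[x=1cm,y=1cm,font=\footnotesize,>=latex]
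  \fill[blue!7] (0,0) rectangle (10,1.3);
  \filldraw[draw=blue!55!black,fill=blue!22] (0,0) rectangle (1.5,1.3);
  \filldraw[draw=blue!55!black,fill=blue!22] (8.5,0) rectangle (10,1.3);
  \draw[black!35] (0,1.45)--(10,1.45);
  \draw[orange!45,line width=2pt] (4.5,1.45)--(8.5,1.45);
  \draw[orange!80!black,line width=3pt] (4,1.45)--(4.5,1.45);
  \draw[orange!80!black,line width=3pt] (8.5,1.45)--(10,1.45);
  \node at (.75,.65) {$Y_{i-1}$};
  \node at (9.25,.65) {$Y_i$};
  \node[above] at (4.25,1.52) {seeds};
  \node[above] at (9.25,1.52) {new layer};
  \draw[->] (4,.75)--(6,.75) node[midway,below] {$w$};
\end{tikzpicture}
\caption{Adding a lateral layer. A smaller droplet starts from seeds in the
next hyperplane and travels inside it. Its inward support lies in the shaded
tube, and is pebbled afresh from $Y_{i-1}$ whenever it is needed.}
\label{fig:widen}
\end{figure}

\begin{proof}
Use downward induction on $|\sigma|$, for all $j$ and $\eta$ at once. The
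induction hypothesis is used only for lateral sets $\sigma+v\in\K$, so a maximal
lateral set needs no separate treatment. We may assume that $F_\sigma(a)$
contains a point $z$, as otherwise $F_\sigma(a+N\bar w)$ is empty.

We first describe one attempt to build the droplet. Put $\nu=m^{\eta/(2d+2)}$ and
$\lambda=\nu/m$. Let $b_0,\ldots,b_J$ be the route from
$\lambda a+(1-\lambda)\bar z$ to $a$. Every step raises one coordinate, $J\le Cm$,
and $b_i\le a$. Each $b_i$ is $(m_i,j+1)$-regular for some $m_i\in[\nu,m]$. Put
\[
 N_i=\lceil e^{m_i^{\eta/2}}\rceil,\qquad t_i=N_1+\cdots+N_i,\qquad
 Y_i=F_\sigma(b_i+t_i\bar w),
\]
with $t_0=0$, and let $T'=T_\sigma(a,t_J)$. Let $\mathcal E_i$ be the event that
each site of $Y_i$ is $C_1m^d$-reachable from $Y_{i-1}\cup(A\cap T')$ in $T'$. We
claim that, for large $C_1$ and $K$,
\begin{equation}\label{eq:step}
 \PP(\mathcal E_i^c)\le CN_ie^{-m_i^\gamma}+e^{-m_i^\gamma/2}\le 2e^{-\nu^\gamma/2}.
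\end{equation}
The second inequality holds because $\eta/2<\gamma$. For the first, write
$b_i=b_{i-1}+\one_v$. Taking $K$ large makes $\nu$ exceed any fixed power of
$\ell$, so the estimates used below apply at scale $m_i$.

Suppose $\ip vw\ne0$. Apply Lemma~\ref{lem:slide} to the segment from
$b_{i-1}+t_{i-1}\bar w$ to $b_i+t_i\bar w$, which consists of $(m_i,j+2)$-regular
vectors. Only coordinates $u$ with $\ip uw>0$ increase along it. Indeed, if
$\ip vw<0$, then coordinate $v$ changes by $1+N_i\ip vw\le0$. The set $\Gamma$
lies in $T'$, so \eqref{eq:step} follows.

Suppose $\ip vw=0$. Consider the two tubes
\[
 T_1=T_\sigma(b_{i-1}+t_{i-1}\bar w,N_i),\qquad
 T_2=T_{\sigma+v}(b_i+t_{i-1}\bar w,N_i),
\]
both contained in $T'$ (Figure~\ref{fig:widen}). The set $Y_i$ is the union of a
subset of $T_1$ and the layer $F_{\sigma+v}(b_i+t_i\bar w)$. By
Lemma~\ref{lem:slide}, each site of $T_1$ is $Cm^d$-reachable from
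$Y_{i-1}\cup(A\cap T_1)$, except with probability $CN_ie^{-m_i^\gamma}$. If
$\sigma+v\notin\K$, the layer is empty. Otherwise apply the induction hypothesis
to $\sigma+v$ with exponent $\eta/2$. Except with probability
$e^{-m_i^\gamma/2}$, each site of the layer is $Cm^d$-reachable from $A\cap T_2$
in $T_2$ under $\U_{\sigma+v}$. Now use Lemma~\ref{lem:support} for the vectors
$b_i+t\bar w$. It shows that every such pebbling is also a pebbling from
$(A\cap T_2)\cup T_1$ under $\U_\sigma$. Then (P1) gives~\eqref{eq:step}.

The attempt \emph{succeeds} if $Y_0\subset A$ and all $\mathcal E_i$ occur. In
that case (P2) shows that each site of $Y_J=F_\sigma(a+t_J\bar w)$ is
$Cm^d$-reachable from $A\cap T'$ in $T'$. Since $\nu$ is a fixed power of $m$,
\eqref{eq:step} gives $\sum_i\PP(\mathcal E_i^c)\le1/2$. All these events are
increasing, and $\log(1/q)\le\ell$. By Harris's inequality the attempt succeeds
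with probability at least
\[
 \tfrac12q^{C\nu^d}\ge e^{-\nu^{d+1}}=e^{-m^{\eta/2}} .
\]

Translate the attempt by multiples of $\lceil t_J+Cm\rceil w$, with $C$ large
enough that the copies of $T'$ are disjoint. Since $t_J\le Cme^{m^{\eta/2}}$, at
least $\exp\{m^\eta-2m^{\eta/2}\}$ copies lie in $T$. These attempts are
independent, so they all fail with probability at most $e^{-m}$.

Finally, for each integer $t\in[0,N]$ apply Lemma~\ref{lem:slide} from
$a+t\bar w$ to $a+N\bar w$. The total probability of failure is at most
$CN^2e^{-m^\gamma}$. If some attempt succeeds and none of these slides fails, (P1)
gives the conclusion. Since $\eta<\gamma$, we have
$e^{-m}+CN^2e^{-m^\gamma}\le e^{-m^\gamma/2}$.
\end{proof}

\subsection{Closing the induction}
\begin{proof}[Proof of Proposition~\ref{prop:local} and Theorem~\ref{thm:pebbles}]
Choose a linear functional $\varphi$, injective on $\ZZ^d$, with $\varphi(w)>0$.
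Given $m$, take $a=mh+\bar z$ with $z$ chosen so that the origin is a point of
$P(a)$ maximizing $\varphi$. Given $N$, put
\[
 \Omega=T_\varnothing(a-N\bar w,N).
\]
Then $\varphi<0$ on $\Omega\setminus\{0\}$. Also $|\Omega|\le CNm^d$, and $\Omega$
lies within distance $|w|N+Cm$ of the origin. Note that a site reachable from
$A\cap\Omega$ in $\Omega$ is infected by the bootstrap process in $\Omega$.

Suppose $s=0$, and let $m$ be a large constant. Among the sets
$F_\varnothing(a-t\bar w)$ with integer $t\in[0,N]$ there are $N/C$ disjoint ones.
Each consists of seeds with probability at least $q^C$. If one does, the origin is
$Cm^d$-reachable by Lemma~\ref{lem:slide}. The probability of failure is at most
$\exp\{-q^CN/C\}\le e^{-\sqrt N}$ for $N\ge q^{-3C}$. Take
$N=\lceil q^{-3C}\rceil$ for the theorem and $N=\lfloor n/(2|w|)\rfloor$ for the
proposition.

Suppose $s\ge1$. Apply Proposition~\ref{prop:widen} with $\sigma=\varnothing$ and
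$\eta=\gamma/2$. For $m\ge\ell^K$ and $N=\lceil e^{m^{\gamma/2}}\rceil$, the origin
is $Cm^d$-reachable except with probability $e^{-m^\gamma/2}$.

For the theorem take $m=\ell^K$. Then $\log|\Omega|\le2m^{\gamma/2}$, so the
probability of failure is below $1/(8|\Omega|)$. Any fixed power of $\ell$ is at
most $\exp_{(r-2)}(q^{-C})$ for a suitable $C$.

For the proposition let $n\ge\exp(2\ell^K)$, which holds if
$n\ge\exp_{(r-1)}(q^{-C})$. Define $m$ by $e^{m^{\gamma/2}}=\sqrt n$. Then
$m\ge\ell^K$, and $\Omega$ lies in the ball of radius $n$. The probability of
failure is at most $e^{-(\log n)^2/8}\le n^{-d-1}$.
\end{proof}

\section{The relaxation time}\label{sec:relax}
Fix $k$, $\Omega$ and $\varphi$ from Theorem~\ref{thm:pebbles}. Let $G$ be the
event that the origin is $k$-reachable from $A\cap(\Omega\setminus\{0\})$ in
$\Omega$, and let $G_x$ be its translate by $x$. Conditioning on the origin being
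healthy costs a factor of at most two, so
\begin{equation}\label{eq:likely}
 \mu(G^c)\le\frac1{4|\Omega|}.
\end{equation}
We compare the KCM with the dynamics that resamples $x$ whenever $G_x$ holds.

\subsection{A likely constraint}
The next inequality comes from~\cite{MT}. We include a proof of the case we need.

\begin{lemma}[The auxiliary dynamics]\label{lem:likely}
Every local $f$ satisfies $\Var f\le4\sum_x\mu(\one_{G_x}\Var_xf)$.
\end{lemma}
\begin{proof}
Order the sites by $\varphi$. Write $f=\sum_Sf_S$ for the orthogonal decomposition
in which $f_S$ depends on the sites of $S$ and has mean zero in each of them. Put
$g_x=\sum_{S\ni x}f_S$, which is $f$ minus its average over the state of $x$. Let
$M_x$ average over all sites before $x$. Let $M_x'$ average only over the sites
before $x$ that lie outside $x+\Omega$. Since $M_xg_x=\sum_{\min S=x}f_S$, we have
$\Var f=\sum_x\|M_xg_x\|_2^2$.

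The event $G_x$ depends only on the sites of $x+\Omega$ other than $x$, all of
which come before $x$. Hence
\[
 M_xg_x=M_x(\one_{G_x}g_x)+M_x(\one_{G_x^c}M_x'g_x).
\]
The squared norm of the first term is at most $\mu(\one_{G_x}\Var_xf)$. By the
Cauchy--Schwarz inequality, that of the second is at most
$\mu(G^c)\|M_x'g_x\|_2^2$. A term $f_S$ occurs in $M_x'g_x$ only if $S\ni x$ and
$\min S\in x+\Omega$. For a given $S$ this allows at most $|\Omega|$ sites $x$.
Therefore
\[
 \Var f\le2\sum_x\mu(\one_{G_x}\Var_xf)+2\mu(G^c)|\Omega|\Var f,
\]
and \eqref{eq:likely} completes the proof.
\end{proof}

\subsection{Undoing the moves}
A \emph{legal flip} changes the state of a supported site. A pebbling may delete
sites that are not supported, so it need not consist of legal flips. Put
\[
 k'=\lceil3k^2\log_2(|\Omega|+1)\rceil,\qquad W=(|\Omega|+1)^{k'} .
\]

\begin{lemma}[A reversible path]\label{lem:undo}
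Suppose $G$ holds and $0\notin A$. There is a sequence of at most $W$ legal flips
in $\Omega$ leading from $A$ to $A\cup\{0\}$ without repeating a configuration.
Every configuration on the way consists of $A$ and at most $k'$ further sites of
$\Omega$.
\end{lemma}
\begin{proof}
Take a shortest pebbling with all $|B_i|\le k$ and $B_J=\{0\}$. Its sets are
distinct, so $J\le(|\Omega|+1)^k$. To a set of indices $I\subset\{0,\ldots,J\}$
associate the configuration $A\cup\bigcup_{i\in I}B_i$. If $i-1\in I$, then
inserting or removing the index $i$ changes at most one site, namely the one added
at step $i$. That site is supported by $A\cup B_{i-1}$, so any change is a legal
flip.

We claim that if $1\le J\le2^p$, such moves lead from $\{0\}$ to $\{0,J\}$ while
never holding more than $p+1$ nonzero indices. For $J=1$ this is clear. Otherwise
choose $0<J'<J$ with $J',J-J'\le2^{p-1}$. By induction go to $\{0,J'\}$. Next go to
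$\{0,J',J\}$, with $J'$ playing the part of $0$. Then reverse the first stage to
remove $J'$. This proves the claim.

Take $p=\lceil\log_2J\rceil$. The resulting path runs from $A$ to $A\cup\{0\}$ and
has at most $k(p+1)\le k'$ extra infected sites at any time. There are at most $W$
such configurations, so erasing loops gives the bound on its length.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} and Corollary~\ref{cor:time}]
Only the upper bounds remain. Condition on the states outside $\Omega$. Write
$\nabla_yf$ for the change in $f$ when $y$ is flipped, so that
$\Var_yf=q(1-q)(\nabla_yf)^2$. For $A\in G$ with $0\notin A$, the value of
$\nabla_0f$ is a sum of at most $W$ increments along the path in
Lemma~\ref{lem:undo}. Apply the Cauchy--Schwarz inequality to this sum.

A configuration $\xi$ lies on the paths of at most $W$ starting configurations
$A$, since $A$ is obtained from $\xi$ by healing at most $k'$ sites of $\Omega$.
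For each of them the conditional probability of $A$ is at most $q^{-k'}$ times
that of $\xi$. It follows that
\begin{align*}
 \mu(\one_G\Var_0f)&=q\,\mu\bigl(\one_G\one_{\{0\notin A\}}(\nabla_0f)^2\bigr)\\
 &\le qW^2q^{-k'}\sum_{y\in\Omega}\mu\bigl(\chi_y(\nabla_yf)^2\bigr)
 \le2W^2q^{-k'}\sum_{y\in\Omega}\mu(\chi_y\Var_yf).
\end{align*}
Sum the translates of this inequality and use Lemma~\ref{lem:likely}. We obtain
$\Trel\le8|\Omega|W^2q^{-k'}$, and so
\[
 \log\Trel\le Ck^2\,\log(|\Omega|+1)\,\log\frac{|\Omega|+1}{q}.
\]
For $r\ge2$, Theorem~\ref{thm:pebbles} bounds the right side by a fixed power of
$\exp_{(r-2)}(q^{-C})$. Increasing $C$ gives~\eqref{eq:main}. For $r=1$ the right
side is $O(\log^2(1/q))$. Finally, \eqref{eq:persistence} gives
$\EE\tau\le\Trel/q$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AD}
D.~Aldous and P.~Diaconis,
\emph{The asymmetric one-dimensional constrained Ising model: rigorous results},
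J. Stat. Phys. \textbf{107} (2002), 945--975.

\bibitem{BBMS}
P.~Balister, B.~Bollob\'as, R.~Morris and P.~Smith,
\emph{Universality for monotone cellular automata}, arXiv:2203.13806.

\bibitem{BBMSup}
P.~Balister, B.~Bollob\'as, R.~Morris and P.~Smith,
\emph{The critical length for growing a droplet}, arXiv:2203.13808.

\bibitem{BBMSsub}
P.~Balister, B.~Bollob\'as, R.~Morris and P.~Smith,
\emph{Subcritical monotone cellular automata},
Random Structures Algorithms \textbf{64} (2024), 38--61.

\bibitem{Bennett}
C.~H.~Bennett,
\emph{Time/space trade-offs for reversible computation},
SIAM J. Comput. \textbf{18} (1989), 766--776.

\bibitem{BSU}
B.~Bollob\'as, P.~Smith and A.~Uzzell,
\emph{Monotone cellular automata in a random environment},
Combin. Probab. Comput. \textbf{24} (2015), 687--722.

\bibitem{CMRT}
N.~Cancrini, F.~Martinelli, C.~Roberto and C.~Toninelli,
\emph{Kinetically constrained spin models},
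Probab. Theory Related Fields \textbf{140} (2008), 459--504.

\bibitem{CDG}
F.~Chung, P.~Diaconis and R.~Graham,
\emph{Combinatorics for the East model},
Adv. in Appl. Math. \textbf{27} (2001), 192--206.

\bibitem{FA}
G.~H.~Fredrickson and H.~C.~Andersen,
\emph{Kinetic Ising model of the glass transition},
Phys. Rev. Lett. \textbf{53} (1984), 1244--1247.

\bibitem{HT}
I.~Hartarsky and C.~Toninelli,
\emph{Kinetically Constrained Models},
SpringerBriefs in Mathematical Physics, Springer, 2025.

\bibitem{KP}
V.~Koval and Y.~Peres,
\emph{The tower transition in majority bootstrap percolation},
arXiv:2611.33087.

\bibitem{MMT}
F.~Martinelli, R.~Morris and C.~Toninelli,
\emph{Universality results for kinetically constrained spin models in two
dimensions},
Comm. Math. Phys. \textbf{369} (2019), 761--809.

\bibitem{MT}
F.~Martinelli and C.~Toninelli,
\emph{Towards a universality picture for the relaxation to equilibrium of
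kinetically constrained models},
Ann. Probab. \textbf{47} (2019), 324--361.

\bibitem{Schonmann}
R.~H.~Schonmann,
\emph{On the behavior of some cellular automata related to bootstrap
percolation},
Ann. Probab. \textbf{20} (1992), 174--193.

\end{thebibliography}
\end{document}
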